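\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ints}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{quest}{Question}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Small heights and class groups]{Elements of small height
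and torsion in class groups of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field of degree $d$ and absolute discriminant
$D$. In 2007, Ellenberg and Venkatesh showed under the Generalized
Riemann Hypothesis that the $\ell$-torsion of the class group of $K$
has order $O(D^{1/2-\delta+\eps})$, with $\delta=1/(2\ell(d-1))$.
Ellenberg then asked whether a count of the generators of $K$ of
small height would give a larger saving. We answer his question
affirmatively for all $d\geq 40\ell$, and we find the order of
magnitude of the resulting saving whenever $\ell\geq\log_2 d$. We
also show, under the same Hypothesis, that one may take
$\delta=1/(16\ell^2)$ for every number field, regardless of its
degree. For pure fields of odd degree, this bound is unconditional.
\end{abstract}

\maketitle

Let $K$ be a number field of degree $d\geq 2$, let $D$ be the
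absolute value of its discriminant, and let $\Cl_K$ be its ideal
class group. For an integer $\ell\geq 2$, write $\Cl_K[\ell]$ for the
group of classes whose $\ell^{\text{th}}$ power is trivial. Landau's
estimate for the class number gives the so-called trivial bound
$$\#\Cl_K[\ell]\leq\#\Cl_K\ll_{d,\eps}D^{1/2+\eps}.$$

The first inequality is sometimes an equality. For example, the class
group of $\QQ(\sqrt{-21})$ is $(\ZZ/2\ZZ)^2$, which is all
$2$-torsion. Such behavior cannot persist among imaginary quadratic
fields, however. By genus theory their $2$-torsion has order
$O(D^{\eps})$, while by Siegel's theorem their class numbers are
$D^{1/2+o(1)}$. Following Brumer and Silverman \cite{BS}, Duke
\cite{Duke}, and Zhang \cite{Zha}, one expects that
$\#\Cl_K[\ell]=O(D^{\eps})$ for all fixed $d$ and $\ell$.

Unconditional improvements on the exponent $1/2$ have been found in a
number of cases. For $3$-torsion in quadratic fields, they are due to
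Pierce \cite{Pie}, Helfgott and Venkatesh \cite{HV}, Ellenberg and
Venkatesh \cite{EV}, and Chan and Koymans \cite{CK}. For $\ell=2$ and
any $d$, Bhargava, Shankar, Taniguchi, Thorne, Tsimerman, and Zhao
\cite{BSTTTZ} obtained the exponent $1/2-1/(2d)$. There are also
results for special Galois groups, such as those of Wang \cite{Wang},
and for almost all fields in various families; see
\cite{FW,LTZ,PTW}.

For general $d$ and $\ell$, the strongest bound known to us assumes
the Generalized Riemann Hypothesis (GRH). It is the estimate
\begin{equation}
\label{eq:EV}
\#\Cl_K[\ell]\ll_{d,\ell,\eps}D^{\frac12-\frac{1}{2\ell(d-1)}+\eps}
\end{equation}
of Ellenberg and Venkatesh \cite{EV}. They observed that if
$\Cl_K[\ell]$ is large, then there are small split primes
$\fp\neq\fq$ for which $(\fp/\fq)^{\ell}$ is generated by an element
of small height. That element generates the field $K$, and a
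generator of $K$ has height at least a constant times
$D^{1/(2d-2)}$. The saving in \eqref{eq:EV}, like the one in
\cite{BSTTTZ}, tends to zero as $d$ grows.

In 2008, Ellenberg \cite{Ell} pointed out that the argument can
tolerate generators of small height, provided that there are few of
them. Let $N_K(X)$ be the number of $\beta\in K$ with $\QQ(\beta)=K$
and relative height $H(\beta)\leq X$ (see
Section~\ref{sect:nota}). Set
$$M_{K,\ell}=\inf_{X\geq 1}X^{-1/\ell}\bigl(1+N_K(X)\bigr)
\qquad\text{and}\qquad
f(\ell,d)=\liminf_{\substack{[K:\QQ]=d\\ D\to\infty}}
\frac{-\log M_{K,\ell}}{\log D}.$$
Under GRH, the saving in \eqref{eq:EV} may be replaced by
$f(\ell,d)$, which is at least as large.

\begin{quest}
{\rm (Ellenberg, 2008)} \\
How large is $f(\ell,d)$? In particular, is it greater than
$1/(2\ell(d-1))$?
\end{quest}

Frei and Widmer \cite{FW} carried out Ellenberg's proposal on average
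over families of fields, and Heath-Brown \cite{HB} used a related
count for individual quadratic and cubic fields. In the opposite
direction, Widmer \cite{Wid} showed that
$f(\ell,d)=1/(2\ell(d-1))$ if $\ell\geq d/2$. We will see that the
answer changes once $d$ is large compared with $\ell$.

\begin{mthm}
Let $d\geq 2$ and $\ell\geq 2$ be integers.
\begin{enumerate}
\item[\rm a.] Unconditionally,
$$\frac{1}{4\ell\bigl(16\ell+\log_2(2d)\bigr)}\leq f(\ell,d)
\leq\frac{1}{\ell\min\{\ell,d-1\}}.$$
In particular, $f(\ell,d)>1/(2\ell(d-1))$ for all $d\geq 40\ell$.
\item[\rm b.] If $K$ is a number field of degree $d$ whose Dedekind
zeta function satisfies the Riemann Hypothesis, then
$$\#\Cl_K[\ell]\ll_{d,\ell,\eps}D^{\frac12-\frac{1}{16\ell^2}+\eps}.$$
\end{enumerate}
\end{mthm}

Part~(b) improves on \eqref{eq:EV} for every field of degree
$d>8\ell+1$, with no condition on its Galois group or its subfields.
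It comes from the unconditional inequality of
Theorem~\ref{thm:class}; the Riemann Hypothesis serves only to supply
ideals of small norm.

Both parts depend on the growth of products of $\QQ$-subspaces of
$K$. If $V_1,\ldots,V_r$ are spanned by tuples of height at most $Y$,
and if $V_1\cdots V_r=K$, then a determinant estimate gives
$D^{1/2}\ll Y^r$. Hence such products must grow slowly. On the other
hand, a linear version of Kneser's addition theorem says that the
powers of a generating subspace of dimension $k$ fill out $K$ in
fewer than $2d/k$ steps. It follows that
$k/d$ is $O(\log Y/\log D)$. Lattice points of height at most $Y$
with a common denominator and a common archimedean bound therefore
number only $Y^{O(\log Y/\log D)}$, and the degree has cancelled from
the exponent. This is an arithmetic form of Castelnuovo's bound for
the genus of a curve, and it yields part~(b). In part~(a) the
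denominators vary. There we find a single subspace $V$ which every
generator of small height nearly preserves, and we apply Kneser's
theorem to the tangent spaces of the variety of all elements that
nearly preserve $V$.

Section~\ref{sect:nota} fixes notation and recalls some standard
estimates. Section~\ref{sect:prod} contains the linear algebra. In
Section~\ref{sect:det} we prove the determinant estimate and the
analogue of Castelnuovo's bound. Parts~(a) and~(b) of the Main
Theorem are proven in Sections~\ref{sect:gen} and~\ref{sect:class},
respectively, and those two sections are independent of each other.

\section{Heights, Boxes, and Units}
\label{sect:nota}

Throughout, $K$ is a number field of degree $d\geq 2$, with ring of
integers $\ints_K$ and absolute discriminant $D$. The letter $\sigma$
runs over the $d$ embeddings of $K$ in $\CC$, and $\Nm$ denotes the
absolute norm. Subspaces of $K$, and their dimensions, are always
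taken over $\QQ$. We write $A\ll B$ if $A\leq CB$ for some constant
$C$. Such constants may depend on $d$, and on $\ell$ and $\eps$ when
those are present, but not otherwise on $K$. It will be convenient to
set
$$g_K=\frac12\log\frac{D}{d^d},$$
a quantity which plays the part of the genus of a curve.

\subsection{Heights}
Given a nonzero tuple $x=(x_1,\ldots,x_m)$ of elements of $K$, let
$\fc(x)$ be the fractional ideal generated by its entries. The
(relative, multiplicative) {\em height} of $x$ is
$$H(x)=\frac{1}{\Nm\fc(x)}\prod_{\sigma}\max_i|\sigma x_i|.$$
For $\beta\in K$ we write $H(\beta)=H(1,\beta)$. The integral ideal
$\fc(1,\beta)^{-1}$ is the {\em denominator} of $\beta$, and its norm
is at most $H(\beta)$. We will use the standard facts that
$H(1/\beta)=H(\beta)$ for $\beta\neq 0$, and that
$H(\beta-\beta')\leq 2^dH(\beta)H(\beta')$.

\subsection{Boxes}
The following sets are the spaces of sections of Arakelov divisors,
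but we will not need that language.

\begin{defin}
Let $\fc$ be a fractional ideal of $K$, and let
$\rho=(\rho_{\sigma})$ be a family of positive real numbers. The
associated {\em box} is
$$B=\{x\in\fc:|\sigma x|\leq\rho_{\sigma}\text{ for all }\sigma\},$$
and its {\em size} is $Y=(\Nm\fc)^{-1}\prod_{\sigma}\rho_{\sigma}$.
\end{defin}

Every nonzero tuple of elements of $B$ has height at most $Y$. In
particular, $Y\geq 1$ if $B\neq\{0\}$.

\begin{lemma}
\label{lem:pack}
Let $B$ be a box of size $Y$ which spans a subspace of dimension
$k\geq 1$. Then $\#B\leq 3^dY^{k/d}$.
\end{lemma}

\begin{proof}
Let $V$ be the span of $B$, and give $V\otimes\RR$ the norm
$\|x\|=\max_{\sigma}|\sigma x|/\rho_{\sigma}$. A nonzero $x\in\fc$
satisfies $\prod_{\sigma}|\sigma x|\geq\Nm\fc$, so distinct points of
$B$ are at distance at least $Y^{-1/d}$. The open balls of radius
$Y^{-1/d}/2$ about these points are therefore disjoint, and they lie
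in the ball of radius $1+Y^{-1/d}/2$ about $0$. Comparing volumes, we
find that $\#B\leq(2Y^{1/d}+1)^k\leq 3^dY^{k/d}$.
\end{proof}

\subsection{Units}
Let $E$ be the space of real vectors $(t_{\sigma})$ with
$\sum t_{\sigma}=0$ and $t_{\bar{\sigma}}=t_{\sigma}$, equipped with
the supremum norm. Define a homomorphism $\Lambda:K^{\times}\to E$ by
$$\Lambda(\xi)=
\Bigl(\log|\sigma\xi|-\frac1d\log|\Nm\xi|\Bigr)_{\sigma}.$$
By Dirichlet's unit theorem, $\Lambda(\ints_K^{\times})$ is a lattice
in $E$. Its covolume is the regulator $R_K$, up to a factor depending
only on the signature of $K$. Landau's bound for the residue of the
Dedekind zeta function gives
\begin{equation}
\label{eq:landau}
R_K\cdot\#\Cl_K\ll D^{1/2+\eps}.
\end{equation}

\begin{lemma}
\label{lem:cover}
The torus $E/\Lambda(\ints_K^{\times})$ can be covered by $O(R_K)$
balls of radius $1$.
\end{lemma}

\begin{proof}
If $E=0$, then $R_K=1$ and one ball suffices. Otherwise, recall that
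only finitely many algebraic integers of degree at most $d$ have all
their conjugates of absolute value at most $e$. Thus there is some
$\eta\in(0,1]$, depending only on $d$, such that every nonzero vector
of $\Lambda(\ints_K^{\times})$ has norm at least $\eta$. Choose a
maximal subset of the torus whose points are at mutual distance at
least $\eta$. The balls of radius $\eta$ about these points cover the
torus. The open balls of radius $\eta/2$ are disjoint and embedded,
so there are $O(R_K)$ of them.
\end{proof}

\section{Products of Subspaces}
\label{sect:prod}

If $U$ and $V$ are subspaces of $K$, then $UV$ denotes the span of
all products $uv$ with $u\in U$ and $v\in V$. The {\em stabilizer} of
a nonzero subspace $W$ is $\{x\in K:xW\subseteq W\}$, which is a
subfield of $K$. We will use the following analogue of Kneser's
theorem, proven in \cite{HLX} for arbitrary separable extensions.

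\begin{thm}
\label{thm:kneser}
{\rm (Hou, Leung, and Xiang)}
Let $U$ and $V$ be nonzero subspaces of $K$, and let $F$ be the
stabilizer of $UV$. Then
$$\dim UV\geq\dim U+\dim V-\dim F.$$
\end{thm}

At the cost of a factor of two, one can remove the stabilizer from
the statement. The corresponding fact for groups is due to Olson; see
\cite{EL} for linear versions of his results. We include the short
deduction.

\begin{lemma}
\label{lem:grow}
Let $V$ be a subspace of $K$ of dimension $k$ which contains $1$ and
generates $K$ as a field. Then:
\begin{enumerate}
\item[\rm a.] For every nonzero subspace $U$, either $UV=K$ or
$\dim UV\geq\dim U+k/2$.
\item[\rm b.] $V^j=K$ for some positive integer $j<2d/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $UV\neq K$, and let $F$ be the stabilizer of $UV$. Then
$F\neq K$, and hence $V\not\subseteq F$. Since $1\in V$, the
$F$-vector space $VF$ has dimension at least two over $F$. Therefore
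$$\dim VF-\dim F\geq\tfrac12\dim VF\geq k/2.$$
Because $U(VF)=UV$, part~(a) follows from Theorem~\ref{thm:kneser}
applied to $U$ and $VF$.

By part~(a) and induction, $\dim V^j\geq\min\{d,(j+1)k/2\}$ for all
$j\geq 1$. Part~(b) follows on taking $j=\lceil 2d/k\rceil-1$.
\end{proof}

\begin{example}
The term $k/2$ cannot be increased in general. Let $F$ be a subfield
with $[K:F]\geq 3$, let $\beta$ generate $K$, and take
$U=V=F+F\beta$. Then $UV=F+F\beta+F\beta^2$ has dimension exactly
$\dim U+k/2$, and it is a proper subspace as soon as $[K:F]\geq 4$.
\end{example}

\section{Determinants and the Discriminant}
\label{sect:det}

Our main estimate bounds the discriminant using any basis of $K$ that
consists of products. For the powers of a single element, it is the
inequality of Mahler and Silverman \cite{Sil}. The device of applying
Hadamard's inequality to a basis of products indexed by digits, so
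that each basis element has only logarithmically many factors,
appears in Benedetto's estimate for van der Monde determinants
\cite[Lemma~4.1]{Ben}. We will use bases of that kind in
Section~\ref{sect:gen}.

\begin{lemma}
\label{lem:det}
Let $x^{(1)},\ldots,x^{(r)}$ be nonzero tuples of elements of $K$,
and let $V_i$ be the span of the entries of $x^{(i)}$. If
$V_1\cdots V_r=K$, then
$$g_K\leq\sum_{i=1}^r\log H(x^{(i)}).$$
\end{lemma}

\begin{proof}
By hypothesis, $K$ has a basis $w_1,\ldots,w_d$ in which each $w_j$
is a product of one entry from each tuple. All the $w_j$ lie in the
fractional ideal $\fc=\prod_i\fc(x^{(i)})$, and they generate a
subgroup of finite index in it. Hence
$$|\det(\sigma w_j)|\geq D^{1/2}\Nm\fc.$$
The row of this matrix indexed by $\sigma$ has Euclidean length at
most $d^{1/2}\prod_i\max_n|\sigma x^{(i)}_n|$. By Hadamard's
inequality, then,
$$D^{1/2}\Nm\fc\leq
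d^{d/2}\prod_{i}\prod_{\sigma}\max_n|\sigma x^{(i)}_n|.$$
Now divide by $d^{d/2}\Nm\fc$ and take logarithms.
\end{proof}

If $\theta$ generates $K$, then $d-1$ copies of the tuple
$(1,\theta)$ give $g_K\leq(d-1)\log H(\theta)$. Thus $N_K(X)=0$ for
$(d-1)\log X<g_K$, and we recover the known bound
\begin{equation}
\label{eq:ftriv}
f(\ell,d)\geq\frac{1}{2\ell(d-1)}.
\end{equation}

One might fear that the fields which nearly attain the bound of
Mahler and Silverman contain a great many other elements of small
height. The next result shows that they contain only the obvious
ones. It is an analogue of the classical description of pencils of
low degree on a smooth plane curve, which goes back to Max Noether;
see \cite{ACGH}.

\begin{prop}
\label{prop:noether}
Let $K=\QQ(\theta)$, and let $\beta\in K^{\times}$. Let $m$ be the
least integer such that $\beta=P(\theta)/Q(\theta)$ for some
$P,Q\in\QQ[z]$ of degree at most $m$. Then
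$$H(\theta)^m\leq\frac{d^{d/2}H(\theta)^{d-1}}{D^{1/2}}\,H(\beta).$$
\end{prop}

\begin{proof}
The elements $\theta^i$ and $\beta\theta^i$, for $0\leq i\leq d/2$,
are more than $d$ in number, so they are linearly dependent. It
follows that $m\leq d/2$. By the minimality of $m$, the polynomials
$P$ and $Q$ are coprime, and the larger of their degrees is $m$.

Consider the map $(A_0,A_1)\mapsto A_0Q+A_1P$ on pairs of polynomials
of degree at most $d-1-m$. Its domain has dimension $2d-2m$. Its
kernel consists of the pairs $(CP,-CQ)$ with $\deg C\leq d-1-2m$, and
so has dimension $d-2m$. Its image is therefore the full space of
polynomials of degree at most $d-1$. Evaluating at $\theta$ and
dividing by $Q(\theta)$, we see that the elements $\theta^i$ and
$\beta\theta^i$, for $0\leq i\leq d-1-m$, span $K$. Now apply
Lemma~\ref{lem:det} to $(1,\beta)$ and $d-1-m$ copies of
$(1,\theta)$.
\end{proof}

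For instance, suppose that the minimal polynomial of $\theta$ over
$\ZZ$ has squarefree discriminant, of the largest possible order of
magnitude $H(\theta)^{2d-2}$. Then the fraction in the Proposition is
bounded, so every element of small height is a rational function of
$\theta$ of low degree.

In an arbitrary field there is no such distinguished generator.
Nevertheless, the elements of a small box are still confined to a
small subspace, and we can count them.

\begin{thm}
\label{thm:box}
Suppose that $g_K>0$. Let $B$ be a box of size $Y$ which contains $1$
and generates $K$ as a field. Then
$$\#B\leq 3^d\exp\left(\frac{2(\log Y)^2}{g_K}\right).$$
\end{thm}

\begin{proof}
Let $V$ be the span of $B$, and let $k=\dim V$. Then $V$ is spanned
by a tuple of height at most $Y$. By Lemma~\ref{lem:grow}.b, we have
$V^j=K$ for some $j<2d/k$. Lemma~\ref{lem:det} now gives
$g_K\leq(2d/k)\log Y$; that is, $k/d\leq 2(\log Y)/g_K$. The Theorem
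follows from Lemma~\ref{lem:pack}.
\end{proof}

\begin{remark}
Castelnuovo's bound says roughly that a birational linear series of
degree $n$ on a curve of large genus $g$ has dimension $O(n^2/g)$,
and it too is proven by studying the powers of the series; see
\cite[Chapter~III]{ACGH}. The arithmetic analogue of Clifford's
theorem, in which the bound is linear in the degree, is due to
Groenewegen \cite{Gro}. Addition theorems for subspaces have also
been applied to the successive minima of orders by Vemulapalli
\cite{Vem}.
\end{remark}

\begin{example}
\label{ex:pure}
Let $p\nmid d$ be a prime, let $\theta=p^{1/d}>0$, and let
$K=\QQ(\theta)$. Then $p^{d-1}\leq D\leq d^dp^{d-1}$. Given a real
number $y$ with $p^y\geq d^dp$, consider the algebraic integers
$$u=\sum_{i=0}^{d-1}c_i\theta^i,
\qquad\text{where}\quad c_i\in\ZZ,\quad
|c_i|\leq\theta^{y-i}/d,\quad c_1\neq 0.$$
Each of them generates $K$. Indeed, $\theta$ has degree $d$ over the
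$d^{\text{th}}$ cyclotomic field, by Eisenstein's criterion, so
$\sum c_i(\zeta^i-1)\theta^i\neq 0$ for every $d^{\text{th}}$ root of
unity $\zeta\neq 1$. Moreover, $|\sigma u|\leq\theta^y$ for all
$\sigma$. Thus each $u$ has height at most $p^y$, and all of them lie
in one box of size $p^y$ containing $1$.

There are at least $\max\{1,\theta^{y-i}/d\}$ choices for $c_i$. (For
$i=1$, this uses the hypothesis on $y$, which says that
$\theta^{y-1}\geq d$.) Since
$$\sum_{i=0}^{d-1}\max\{y-i,0\}\geq\int_0^d\max\{y-x,0\}\,dx,$$
the number of these elements $u$ is at least
\begin{equation}
\label{eq:many}
\begin{cases}
d^{-d}p^{y^2/(2d)}&\text{if }y\leq d,\\
d^{-d}p^{y/2}&\text{if }y\geq d.
\end{cases}
\end{equation}
Letting $p\to\infty$ with $y\in(1,d]$ fixed, we see that the constant
$2$ in Theorem~\ref{thm:box} cannot be replaced by any number less
than $(d-1)/(4d)$.
\end{example}

\section{Generators of Small Height}
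\label{sect:gen}

Theorem~\ref{thm:box} does not bound $N_K(X)$, because the generators
of height at most $X$ need not lie in a small number of boxes. We
will place them on an algebraic set of small dimension instead. Fix
a $\ZZ$-basis of $\ints_K$, and use it to identify $K$ with $\QQ^d$
and $K\otimes\CC$ with $\CC^d$. By the {\em degree} of an algebraic
set we mean the sum of the degrees of its irreducible components.

\begin{lemma}
\label{lem:count}
Let $\Sigma\subseteq\CC^d$ be an algebraic set defined over $\QQ$, of
dimension at most $m$ and degree at most $\Delta$. Then for all
$X\geq 1$,
$$\#\{\beta\in\Sigma\cap K:H(\beta)\leq X\}\ll\Delta X^{2m/d}.$$
\end{lemma}

\begin{proof}
We may assume that $m\leq d$. Let $L=2X^{2/d}$. By Bertrand's
postulate, there are $d$ distinct primes in the interval $(L,2^dL]$.
Their product exceeds $X$. Hence, if $H(\beta)\leq X$, then at least
one of them does not divide the norm of the denominator of $\beta$.
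It therefore suffices to fix one such prime $q$ and to count those
$\beta$ whose coordinates are $q$-integral.

Suppose that two such elements $\beta\neq\beta'$ have the same
coordinates modulo $q$. Then $q\ints_K$ divides the denominator of
$1/(\beta-\beta')$, so
$$q^d\leq H(\beta-\beta')\leq 2^dX^2=L^d,$$
contrary to the choice of $q$. Thus reduction modulo $q$ is injective
on the set to be counted.

The closure in $\PP^d_{\ZZ}$ of each $\QQ$-irreducible component of
$\Sigma$ is flat over $\ZZ$, so its fiber at $q$ has the same
dimension and degree as that component. The reductions therefore lie
on an affine algebraic set over $\FF_q$ of dimension at most $m$ and
degree at most $\Delta$. Such a set has at most $\Delta q^m$ rational
points; see \cite{LR}. Since $q\ll X^{2/d}$, we are done.
\end{proof}

\begin{lemma}
\label{lem:tangent}
Let $V$ be a subspace of $K$ of dimension $k$, and let $c$ be an
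integer with $0\leq c<k$ and $k+c<d$. Then there is an algebraic set
$\Sigma\subseteq\CC^d$, defined over $\QQ$, of dimension at most $4c$
and degree at most $d^d$, which contains every generator $\beta$ of
$K$ such that $\dim(V+\beta V)=k+c$.
\end{lemma}

\begin{proof}
For $z\in K\otimes\CC$, consider the linear map
$$\mu_z:(V\oplus V)\otimes\CC\to K\otimes\CC,
\qquad (u,v)\mapsto u+zv.$$
Its matrix entries are rational polynomials of degree at most one in
the coordinates of $z$. Hence the set
$\Omega=\{z:\rank\mu_z\leq k+c\}$ is cut out by rational polynomials
of degree at most $d$. By B\'{e}zout's inequality
\cite[Example~12.3.1]{Ful}, it has degree at most $d^d$. Let $\Sigma$
be the union of those components of $\Omega$ which have dimension at
most $4c$. This union is stable under the Galois group, so it is
defined over $\QQ$.

Let $\beta$ be as in the statement, so that $\mu_{\beta}$ has rank
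exactly $k+c$. To show that $\beta\in\Sigma$, it is enough to show
that the Zariski tangent space of $\Omega$ at $\beta$ has dimension
at most $4c$. Put
$$W=V+\beta V\qquad\text{and}\qquad U=\{v\in V:\beta v\in V\}.$$
The image of $\mu_{\beta}$ is spanned by $W$, and its kernel is
spanned by the pairs $(-\beta v,v)$ with $v\in U$. In particular,
$\dim U=k-c>0$.

At a matrix of rank exactly $n$, the tangent space to the variety of
matrices of rank at most $n$ consists of the matrices which carry its
kernel into its image \cite[Chapter~II, \S2]{ACGH}. The derivative of
$\mu_z$ in the direction $\gamma$ is $(u,v)\mapsto\gamma v$. Thus the
tangent space of $\Omega$ at $\beta$ lies in $T\otimes\CC$, where
$$T=\{\gamma\in K:\gamma U\subseteq W\}.$$
Both $U$ and $\beta U$ are contained in $V$. Hence $T$ contains $1$
and $\beta$, and so $T$ generates $K$. On the other hand,
$UT\subseteq W\neq K$. By Lemma~\ref{lem:grow}.a,
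$$k+c\geq\dim UT\geq(k-c)+\tfrac12\dim T,$$
which says that $\dim T\leq 4c$.
\end{proof}

\begin{thm}
\label{thm:gen}
Let $t>1$ and $X>1$ be real numbers such that
$$\bigl(t+\log_2(2d)\bigr)\log X\leq g_K.$$
Then $N_K(X)\ll X^{8/t}$, where the implied constant depends only on
$d$.
\end{thm}

\begin{proof}
Let $S$ be the set of generators of $K$ of height at most $X$, and
let $b=\lfloor d/t\rfloor$. Note that $d/t<b+1\leq d$.

We construct subspaces $V_0\subseteq V_1\subseteq\cdots$ as follows.
Let $V_0=\QQ$. Suppose that $V_i$ has been constructed, and let $k_i$
be its dimension. If $V_i\neq K$, and if there is some
$\beta_{i+1}\in S$ with
\begin{equation}
\label{eq:step}
\dim(V_i+\beta_{i+1}V_i)\geq\min\{d,\ 2k_i,\ k_i+b+1\},
\end{equation}
then set $V_{i+1}=V_i+\beta_{i+1}V_i$. Otherwise, stop. The
dimensions increase strictly, so the process stops at some $V_r$.

We claim that $V_r\neq K$. While $k_i\leq b$, each step either
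doubles the dimension or reaches $K$. There are at most
$\lceil\log_2(b+1)\rceil$ such steps. Once $k_i\geq b+1$, each step
either adds at least $b+1$ to the dimension or reaches $K$. There are
at most $\lceil d/(b+1)\rceil-1$ steps of this second kind. Hence
$$r<\log_2(b+1)+1+\frac{d}{b+1}<t+\log_2(2d).$$
Now $V_r$ is the product of the spans of the tuples $(1,\beta_i)$. If
it were all of $K$, then Lemma~\ref{lem:det} would give
$g_K\leq r\log X$, contradicting the hypothesis. This proves the
claim.

The process therefore stopped because \eqref{eq:step} fails for every
element of $S$. That is, for each $\beta\in S$, the integer
$c=\dim(V_r+\beta V_r)-k_r$ satisfies
$$k_r+c<d,\qquad c<k_r,\qquad\text{and}\qquad 0\leq c\leq b.$$
Applying Lemma~\ref{lem:tangent} to each of the at most $d$ possible
values of $c$, we see that $S$ lies in an algebraic set over $\QQ$ of
dimension at most $4b$ and degree at most $d^{d+1}$. By
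Lemma~\ref{lem:count}, we have $\#S\ll X^{8b/d}\leq X^{8/t}$.
\end{proof}

\begin{proof}[Proof of part {\rm (a)} of the Main Theorem]
Suppose that $D>d^d$. Take $t=16\ell$, and choose $X$ so that
equality holds in the hypothesis of Theorem~\ref{thm:gen}. Then
$M_{K,\ell}\ll X^{-1/(2\ell)}$. Since $g_K=\frac12\log D+O(1)$, this
gives the lower bound for $f(\ell,d)$.

That lower bound exceeds $1/(2\ell(d-1))$ precisely when
$d>32\ell+2\log_2d+3$. If $d\geq 40\ell$, then $d-32\ell\geq d/5$ and
$d\geq 80$. The inequality $d/5>2\log_2d+3$ holds at $d=80$, and
hence, by differentiating, for all $d\geq 80$.

For the upper bound, let $K=\QQ(p^{1/d})$ be as in
Example~\ref{ex:pure}, and write $X=p^y$. If $X<d^dp$, then
$X^{-1/\ell}\gg p^{-1/\ell}$. Otherwise, $N_K(X)$ is bounded below by
\eqref{eq:many}. For $y\leq d$ we obtain
$$X^{-1/\ell}N_K(X)\gg p^{y^2/(2d)-y/\ell}\geq p^{-d/(2\ell^2)},$$
and for $y\geq d$ we obtain
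$X^{-1/\ell}N_K(X)\gg p^{y/2-y/\ell}\geq 1$. Letting $p\to\infty$ and
recalling that $D\geq p^{d-1}$, we conclude that
\[
f(\ell,d)\leq\frac{1}{d-1}
\max\left\{\frac{1}{\ell},\frac{d}{2\ell^2}\right\}
\leq\frac{1}{\ell\min\{\ell,d-1\}}.\qedhere
\]
\end{proof}

\begin{remark}
If $\ell\geq\log_2d$, then $16\ell+\log_2(2d)\leq 18\ell$. Together
with \eqref{eq:ftriv}, the Main Theorem then shows that
$$\frac{1}{72}\leq\ell\min\{\ell,d-1\}\cdot f(\ell,d)\leq 1.$$
For smaller $\ell$, our upper and lower bounds differ by a factor of
order $(\log d)/\ell$. We also do not locate the exact value of $d$,
between $2\ell$ and $40\ell$, at which \eqref{eq:ftriv} first becomes
strict.
\end{remark}

\section{The Bound for the Class Group}
\label{sect:class}

We can now state and prove a more precise form of part~(b) of the
Main Theorem. For $Z\geq 1$, let $I_K(Z)$ be the number of nonzero
ideals of $\ints_K$ of norm at most $Z$.

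\begin{thm}
\label{thm:class}
Let $K$ be a number field of degree $d\geq 2$, let $\ell\geq 2$ be an
integer, and let $\eps>0$. Set $Z=D^{1/(8\ell^2)}$. Then:
\begin{enumerate}
\item[\rm a.] Unconditionally,
$$\#\Cl_K[\ell]\ll D^{1/2+\eps}\,\frac{Z^{1/2}}{I_K(Z)}.$$
\item[\rm b.] If the Dedekind zeta function of $K$ satisfies the
Riemann Hypothesis, then
$$\#\Cl_K[\ell]\ll D^{\frac12-\frac{1}{16\ell^2}+\eps}.$$
\end{enumerate}
The implied constants depend only on $d$, $\ell$, and $\eps$.
\end{thm}

\begin{proof}
By Hermite's theorem, we may assume that $D$ is large in terms of $d$
and $\ell$; in particular, $g_K>0$.

We begin with the pigeonhole argument of Ellenberg and Venkatesh
\cite{EV}. The group $\Cl_K$ contains exactly
$\#\Cl_K/\#\Cl_K[\ell]$ classes which are $\ell^{\text{th}}$ powers.
Choose a fractional ideal in each of them. For every nonzero integral
ideal $\fa$ of norm at most $Z$, write $\fa^{\ell}=\xi_{\fa}\fd$,
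where $\fd$ is one of the chosen ideals and
$\xi_{\fa}\in K^{\times}$. Label $\fa$ by $\fd$, together with one of
the balls of Lemma~\ref{lem:cover} that contains the image of
$\Lambda(\xi_{\fa})$. By \eqref{eq:landau}, there are
$O(D^{1/2+\eps}/\#\Cl_K[\ell])$ labels in all. Hence there are
distinct ideals $\fa_1,\ldots,\fa_m$ with the same label, where
\begin{equation}
\label{eq:pigeon}
\#\Cl_K[\ell]\ll D^{1/2+\eps}\,\frac{m}{I_K(Z)}.
\end{equation}

Let $\beta_1=1$. For $2\leq i\leq m$, multiply
$\xi_{\fa_i}/\xi_{\fa_1}$ by a suitable unit to obtain an element
$\beta_i$ for which $\Lambda(\beta_i)$ has norm at most $2$. Then for
all $i$ and $\sigma$,
\begin{equation}
\label{eq:beta}
\beta_i\ints_K=\fa_i^{\ell}\fa_1^{-\ell}
\qquad\text{and}\qquad
|\sigma\beta_i|\leq e^2\left(\frac{Z}{\Nm\fa_1}\right)^{\ell/d}.
\end{equation}
The $\beta_i$ are distinct, since they generate distinct ideals. Let
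$F=\QQ(\beta_1,\ldots,\beta_m)$. We bound $m$ in two cases.

{\bf Case 1.} Suppose that $F=K$. By \eqref{eq:beta}, all the
$\beta_i$ lie in a single box $B$, with fractional ideal
$\fa_1^{-\ell}$ and size $Y=e^{2d}Z^{\ell}$. This box contains $1$
and generates $K$, so Theorem~\ref{thm:box} applies to it. We have
$$\log Y=\frac{\log D}{8\ell}+O(1)
\qquad\text{and}\qquad g_K=\frac{\log D}{2}+O(1),$$
and therefore
$$\frac{2(\log Y)^2}{g_K}=\frac{\log D}{16\ell^2}+O(1)
=\frac12\log Z+O(1).$$
Thus $m\leq\#B\ll Z^{1/2}$.

{\bf Case 2.} Suppose that $n=[K:F]\geq 2$. Let $J=D\Nm\fa_1$, which
is at most $D^2$, and let $p$ be a rational prime not dividing $J$.
Let $\fq$ be a prime of $F$ above $p$. Since $p$ is unramified in $K$
and prime to $\fa_1$, every prime $\fp$ of $K$ above $\fq$ satisfies
$$\ell\,v_{\fp}(\fa_i)=v_{\fp}(\beta_i)=v_{\fq}(\beta_i).$$
In particular, $v_{\fp}(\fa_i)$ is the same for all $\fp$ above
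$\fq$. The part of $\fa_i$ lying over $p$ is therefore extended from
an ideal of $F$, and its norm is an $n^{\text{th}}$ power.

It follows that $\Nm\fa_i=ac^n$ for some positive integers
$a\leq Z$ and $c\leq Z^{1/2}$, where every prime factor of $a$
divides $J$. The number of possibilities for $a$ is at most
$$Z^{\eps}\prod_{p\mid J}(1-p^{-\eps})^{-1}\ll(ZJ)^{\eps}
\leq D^{3\eps}.$$
Moreover, the number of ideals of $\ints_K$ of any given norm at most
$Z$ is $O(Z^{\eps})$, as it is bounded by the $d$-fold divisor
function. Thus $m\ll Z^{1/2}D^{4\eps}$.

{\bf Final step.} In both cases $m\ll Z^{1/2}D^{4\eps}$. Substituting
this into \eqref{eq:pigeon} and renaming $\eps$, we obtain part~(a).

Under the hypothesis of part~(b), the effective prime ideal theorem
\cite{LO} states that the number of prime ideals of norm at most $Z$
is
$$\operatorname{Li}(Z)+O\bigl(Z^{1/2}\log(DZ^d)\bigr).$$
Since $Z$ is a fixed power of $D$, and $D$ is large, we have
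$I_K(Z)\gg Z/\log Z$. Part~(b) now follows from part~(a), because
$Z^{1/2}=D^{1/(16\ell^2)}$.
\end{proof}

\begin{remark}
Inserting Theorem~\ref{thm:gen} into Ellenberg's inequality would
give a saving which still decays like $1/\log d$. The proof above
avoids that loss because the pigeonhole principle produces elements
with a common denominator. On the other hand, Example~\ref{ex:pure}
shows that the bound for boxes has the correct shape. To obtain a
saving of larger order than $1/\ell^2$ along these lines, one would
have to exploit the fact that the $\beta_i$ generate
$\ell^{\text{th}}$ powers of ideals, which Case~1 ignores. The
conjectured bound $O(D^{\eps})$ remains out of reach of this method.
\end{remark}

\begin{remark}
Much less than GRH is needed. By Theorem~\ref{thm:class}.a, any lower
bound $I_K(Z)\gg Z^{1/2+\eta}$ gives a saving of $\eta/(8\ell^2)$. In
particular, the conclusion of part~(b) holds for almost all fields in
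any family of fixed degree whose members almost all have the expected
number of primes of norm up to a small power of $D$. Results of that
kind may be found in \cite{LTZ,PTW}.
\end{remark}

There are also fields in which small primes are available for
elementary reasons, as Heath-Brown \cite{HB} observed for pure cubic
fields and Widmer \cite{Wid} for pure fields of odd degree. For them,
no hypothesis is needed at all.

\begin{example}
Let $d\geq 3$ be odd, and let $K=\QQ(a^{1/d})$, where $a\in\ZZ$ and
$z^d-a$ is irreducible. We may assume that $a$ is not divisible by
the $d^{\text{th}}$ power of any prime. Every prime factor of $a$
then ramifies in $K$, so $a$ has $O(\log D)$ prime factors.

Let $p\equiv 2\pmod d$ be a prime not dividing $a$. Then $d$ is prime
to both $p$ and $p-1$, so $z^d-a$ has a simple root modulo $p$. By
Hensel's Lemma, $K$ has a prime ideal of norm $p$. The prime number
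theorem for the fixed progression $2$ modulo $d$ now shows that
$I_K(Z)\gg Z/\log Z$ for large $D$. By Theorem~\ref{thm:class}.a,
every pure field of odd degree $d$ satisfies
$$\#\Cl_K[\ell]\ll_{d,\ell,\eps}D^{\frac12-\frac{1}{16\ell^2}+\eps}$$
unconditionally.
\end{example}

\begin{thebibliography}{99}

\bibitem{ACGH}
E.~Arbarello, M.~Cornalba, P.~Griffiths, and J.~Harris,
{\em Geometry of Algebraic Curves, Volume I},
Springer, New York, 1985.

\bibitem{Ben}
R.~Benedetto,
Preperiodic points of polynomials over global fields,
{\em J. Reine Angew. Math.} {\bf 608} (2007).

\bibitem{BSTTTZ}
M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman, and
Y.~Zhao,
Bounds on $2$-torsion in class groups of number fields and integral
points on elliptic curves,
{\em J. Amer. Math. Soc.} {\bf 33} (2020).

\bibitem{BS}
A.~Brumer and J.~Silverman,
The number of elliptic curves over $\QQ$ with conductor $N$,
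{\em Manuscripta Math.} {\bf 91} (1996).

\bibitem{CK}
S.~Chan and P.~Koymans,
A new pointwise bound for $3$-torsion of class groups, preprint.

\bibitem{Duke}
W.~Duke,
Bounds for arithmetic multiplicities,
in {\em Proceedings of the International Congress of Mathematicians},
Vol.~II, Berlin, 1998.

\bibitem{EL}
S.~Eliahou and C.~Lecouvey,
On linear versions of some addition theorems,
{\em Linear Multilinear Algebra} {\bf 57} (2009).

\bibitem{Ell}
J.~Ellenberg,
Points of low height on $\PP^1$ over number fields and bounds for
torsion in class groups,
in {\em Computational Arithmetic Geometry},
Contemp. Math. {\bf 463}, Amer. Math. Soc., 2008.

\bibitem{EV}
J.~Ellenberg and A.~Venkatesh,
Reflection principles and bounds for class group torsion,
{\em Int. Math. Res. Not.} (2007).

\bibitem{FW}
C.~Frei and M.~Widmer,
Averages and higher moments for the $\ell$-torsion in class groups,
{\em Math. Ann.} {\bf 379} (2021).

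\bibitem{Ful}
W.~Fulton,
{\em Intersection Theory}, 2nd ed., Springer, Berlin, 1998.

\bibitem{Gro}
R.~Groenewegen,
An arithmetic analogue of Clifford's theorem,
{\em J. Th\'{e}or. Nombres Bordeaux} {\bf 13} (2001).

\bibitem{HB}
D.~R.~Heath-Brown,
$\ell$-torsion in class groups via Dirichlet series, preprint.

\bibitem{HV}
H.~Helfgott and A.~Venkatesh,
Integral points on elliptic curves and $3$-torsion in class groups,
{\em J. Amer. Math. Soc.} {\bf 19} (2006).

\bibitem{HLX}
X.-D.~Hou, K.~H.~Leung, and Q.~Xiang,
A generalization of an addition theorem of Kneser,
{\em J. Number Theory} {\bf 97} (2002).

\bibitem{LR}
G.~Lachaud and R.~Rolland,
On the number of points of algebraic sets over finite fields,
{\em J. Pure Appl. Algebra} {\bf 219} (2015).

\bibitem{LO}
J.~Lagarias and A.~Odlyzko,
Effective versions of the Chebotarev density theorem,
in {\em Algebraic Number Fields}, Academic Press, London, 1977.

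\bibitem{LTZ}
R.~Lemke Oliver, J.~Thorner, and A.~Zaman,
An approximate form of Artin's holomorphy conjecture and
non-vanishing of $L$-functions,
{\em Invent. Math.} {\bf 235} (2024).

\bibitem{Pie}
L.~Pierce,
The $3$-part of class numbers of quadratic fields,
{\em J. London Math. Soc.} {\bf 71} (2005).

\bibitem{PTW}
L.~Pierce, C.~Turnage-Butterbaugh, and M.~M.~Wood,
An effective Chebotarev density theorem for families of number
fields, with an application to $\ell$-torsion in class groups,
{\em Invent. Math.} {\bf 219} (2020).

\bibitem{Sil}
J.~Silverman,
Lower bounds for height functions,
{\em Duke Math. J.} {\bf 51} (1984).

\bibitem{Vem}
S.~Vemulapalli,
Bounds on successive minima of orders in number fields and scrollar
invariants of curves, preprint.

\bibitem{Wang}
J.~Wang,
Pointwise bound for $\ell$-torsion in class groups: elementary
abelian extensions,
{\em J. Reine Angew. Math.} {\bf 773} (2021).

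\bibitem{Wid}
M.~Widmer,
preprint on Ellenberg's question and on torsion in the class groups
of pure fields.

\bibitem{Zha}
S.-W.~Zhang,
Equidistribution of CM-points on quaternion Shimura varieties,
{\em Int. Math. Res. Not.} (2005).

\end{thebibliography}

\end{document}
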